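\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Infinitely many positive solutions for\\ supercritical problems without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem $-\Delta u=\lambda f(u)$, $u>0$ in $\Omega$, $u=0$ on $\partial\Omega$, where $f(u)$ behaves like $u^p$ at infinity and $\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$. Every $p>5$ is allowed if $N=3$. In a ball, Joseph and Lundgren found a value of $\lambda$ with infinitely many solutions.

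We prove that the same is true in an open and dense set of strictly star--shaped domains. In such a domain the large solutions accumulate at finitely many singular solutions, each with exactly one singular point, and $\lambda$ oscillates around its limit according to an explicit law. In particular, quasilinear problems with principal part $(1+|u|^{2s})|\nabla u|^2$ have infinitely many bounded solutions beyond the growth threshold $2^*(s+1)$.

The proof combines a monotonicity formula with a transversality argument for singular solutions.
\end{abstract}

\section{Introduction}

This paper is concerned with the positive critical points of functionals such as
\[
\frac12\int_\Omega(1+|u|^{2s})|\nabla u|^2dx-\lambda\int_\Omega\Big(\frac{u^2}{2}+\frac{|u|^\mu}{\mu}\Big)dx ,
\]
where $\Omega\subset\R^N$ is a bounded domain, $N\ge3$, $s\ge0$ and $\lambda>0$. They solve the model problem
\begin{equation}\label{model}
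\begin{cases}
-\dv\big((1+u^{2s})\nabla u\big)+s\,u^{2s-1}|\nabla u|^2=\lambda\,(u+u^{\mu-1})&\text{in }\Omega,\\
u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{cases}
\end{equation}

Candela, Palmieri and Salvatore \cite{CPS} showed that the growth of the principal part in $u$ compensates for a supercritical nonlinearity. Under suitable structure conditions, even functionals of this kind have infinitely many bounded critical points if $2(s+1)<\mu<2^*(s+1)$, where $2^*=\frac{2N}{N-2}$. This threshold is the real limit of compactness. Indeed, a change of unknown turns \eqref{model} into
\begin{equation}\label{P}
-\Delta u=\lambda f(u),\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
with $f(u)$ growing like $u^p$, $p+1=\frac{\mu}{s+1}$. So $\mu>2^*(s+1)$ means $p>\frac{N+2}{N-2}$. We ask whether infinitely many solutions can exist in this range, in domains with no symmetry and no topology.

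In a ball the answer is classical. After the work of Gelfand \cite{Ge}, Joseph and Lundgren \cite{JL} proved for $f(u)=(1+u)^p$, with $p$ supercritical and below an exponent that depends on $N$, that the branch of solutions converges to a singular solution while $\lambda$ oscillates around a value $\lambda_*$. Hence there are infinitely many solutions for $\lambda=\lambda_*$. The case $f(u)=u+u^p$ is treated in \cite{BN,MP,DF,GW}. All these results rest on ordinary differential equations.

Much less is known in other domains. Singular solutions have been constructed in domains close to a ball \cite{Re,DD}. By Morse index arguments, Dancer \cite{D1,D2} found infinitely many turning or bifurcation points on unbounded branches in large classes of domains; see also \cite{FZ}. However, the turning points might drift, so this does not give a value of $\lambda$ with infinitely many solutions. Other constructions need a special geometry, such as a small hole \cite{dPW} or a rotational symmetry \cite{WY}. As far as we know, the Joseph--Lundgren phenomenon was not known in domains unrelated to symmetric ones.

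We parametrize the domains which are strictly star--shaped with respect to the origin by
\[
\D=\{h\in C^3(S^{N-1}):h>0\},\qquad \Omega_h=\{r\theta:\ \theta\in S^{N-1},\ 0\le r<h(\theta)\}.
\]
The general statements are Theorems \ref{all} and \ref{main} in Section \ref{results}. For the model problem they give the following result. Here and below, a fraction with denominator $N-3$ means $+\infty$ if $N=3$.

\begin{theorem}\label{mod0}
Let $N\ge3$, $s\ge0$ and
\[
\frac{2N}{N-2}\,(s+1)<\mu<\frac{2(N-1)}{N-3}\,(s+1).
\]
For every $h$ in an open and dense subset of $\D$ there exists $\lambda_*>0$ such that problem \eqref{model}, with $\Omega=\Omega_h$ and $\lambda=\lambda_*$, has infinitely many bounded solutions.
\end{theorem}

The proof has three steps. First, large solutions converge to solutions with finitely many singular points, and the equation exerts no net force on these points. Second, in the supercritical range each singular point lowers the Fredholm index of the problem by one. There is only one free parameter $\lambda$, so in a generic domain a singular solution has exactly one singular point and is nondegenerate. Third, near a nondegenerate singular solution $\lambda$ is an oscillating function of $\log\|u\|_\infty$. Therefore an unbounded continuum of solutions crosses the same value of $\lambda$ infinitely often.

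Several tools come from earlier work. The monotonicity formula and the $\eps$--regularity argument are due to Pacard \cite{Pa}, and strong compactness for the pure power was studied by Wang and Wei \cite{WW}. Lemma \ref{global} and the exclusion of large solutions for small $\lambda$ are in the spirit of Schaaf \cite{Sc}. We need these facts up to the boundary and for general $f$, so we prove them. Transversality with respect to the domain goes back to Saut and Temam \cite{ST}, and counting singular points by an index has an analogue for minimal hypersurfaces \cite{LW}.

Section \ref{abstract} collects the abstract tools. Section \ref{setting} contains the hypotheses on $f$ and the analysis of large solutions. Section \ref{nondeg} deals with nondegenerate singular solutions. The main results are stated and proved in Section \ref{results}.

\section{Abstract setting}\label{abstract}

Throughout the paper,
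\begin{equation}\label{range}
N\ge3,\qquad \frac{N+2}{N-2}<p<\frac{N+1}{N-3},
\end{equation}
and we put
\[
m=\frac2{p-1},\qquad \kappa=\frac{N-2}2-m,\qquad \omega=\sqrt{N-1-(1-\kappa)^2},
\]
\[
\Lambda=\big(m(N-2-m)\big)^{\frac1{p-1}},\qquad \beta=p\Lambda^{p-1}=\frac{N^2}4-(1-\kappa)^2 .
\]
Condition \eqref{range} says that $0<\kappa<\frac12$. The function $U_\infty(x)=\Lambda|x|^{-m}$ solves $-\Delta U=U^p$ in $\R^N\setminus\{0\}$. We use three known facts about this equation.

\begin{theorem}\label{known}
Assume \eqref{range}.
\begin{itemize}
\item[$(i)$] $U_\infty$ is the only positive classical solution in $\R^N\setminus\{0\}$ which is homogeneous of degree $-m$.
\item[$(ii)$] A positive classical solution in $\R^N$ which is $O(|x|^{-m})$ at infinity is radial about some point.
\item[$(iii)$] The radial solution $U$ with $U(0)=1$ is decreasing, and for some complex number $b_0\ne0$
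\[
r^{\frac{N-2}2}(U-U_\infty)(r)=\re(b_0r^{i\omega})+o(1)\quad\text{as }r\to\infty .
\]
The operator $r\partial_r$ may be applied to this expansion.
\end{itemize}
\end{theorem}

Part $(i)$ follows from \cite[Theorem 6.1]{BVV}: positive solutions of $-\Delta\varphi+a\varphi=\varphi^p$ on $S^{N-1}$ are constant if $0<(p-1)a<N-1$ and $p<\frac{N+1}{N-3}$. Here $(p-1)a=N-2+2\kappa$. Part $(ii)$ is the main result of Zou \cite{Zo}. Part $(iii)$ is classical \cite{JL}: as a function of $\log r$, $r^mU$ solves an autonomous equation and tends to the focus $\Lambda$, whose eigenvalues are $-\kappa\pm i\omega$.

Now let $\Omega$ be a bounded $C^3$ domain, let $S\subset\Omega$ consist of $n\ge1$ points, and put $\rho=\dist(\cdot,S)$. Fix $q>N$. For $\gamma\in\R$, let $X_\gamma$ and $Y_\gamma$ be the separable Banach spaces with norms
\[
\|w\|_{X_\gamma}=\sum_{j=0}^2\big\|\rho^{\frac{N-2}2-\gamma+j-\frac Nq}D^jw\big\|_{L^q(\Omega)},\qquad
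\|k\|_{Y_\gamma}=\big\|\rho^{\frac{N+2}2-\gamma-\frac Nq}k\big\|_{L^q(\Omega)},
\]
where the elements of $X_\gamma$ vanish on $\partial\Omega$. By the Sobolev inequality on dyadic annuli,
\begin{equation}\label{embed}
|w|+\rho|\nabla w|\le C\|w\|_{X_\gamma}\,\rho^{\gamma-\frac{N-2}2},
\end{equation}
and the left--hand side is $o(\rho^{\gamma-\frac{N-2}2})$ as $\rho\to0$. The rate $\rho^{-m}$ corresponds to $\gamma=\kappa$.

\begin{lemma}\label{linear}
Let $L=-\Delta-V$, where $\rho^2V$ is bounded and tends to $\beta$ as $\rho\to0$. Let $0<\gamma<1-\kappa$.
\begin{itemize}
\item[$(i)$] $L:X_\gamma\to Y_\gamma$ is a Fredholm operator of index $-n$.
\item[$(ii)$] If $\gamma<\gamma'<1-\kappa$, $w\in X_\gamma$ and $Lw\in Y_{\gamma'}$, then $w\in X_{\gamma'}$.
\item[$(iii)$] Let $\rho^2V-\beta=O(\rho^{2\gamma})$, $\psi\in X_{-\gamma}$ and $L\psi\in Y_\gamma$. Then near each point of $S$, $\psi$ is the sum of an element of $X_\gamma$ and of $\rho^{-\frac{N-2}2}\re(a\rho^{i\omega})$, for some complex $a$.
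\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $V=\beta\rho^{-2}$ near $S$. The product of $\rho^{z-\frac{N-2}2}$ and a spherical harmonic of degree $l$ is a local solution if and only if $z^2=(l+\frac{N-2}2)^2-\beta$. This gives $z=\pm i\omega$ for $l=0$, and real roots with $|z|\ge1-\kappa$ for $l\ge1$.

We apply the theory of elliptic problems with conical points \cite{MaP,LM}. It states that $L$ is Fredholm when $\gamma$ is not the real part of a root, with an index that is locally constant in $\gamma$ and independent of $q$. When $\gamma$ crosses such a value, solutions are expanded in the corresponding local solutions, and the index changes by their number. This gives $(iii)$, and shows that the index at $-\gamma$ exceeds the index at $\gamma$ by $2n$. The two indices are opposite because $L$ is formally self--adjoint. Hence $(i)$ holds.

A general $V$ is a compact perturbation of the previous one, so $(i)$ persists. Part $(ii)$ holds because the indices at $\gamma$ and $\gamma'$ agree and $Y_{\gamma'}$ is dense in $Y_\gamma$. For $(iii)$, move the term $(V-\beta\rho^{-2})\psi\in Y_\gamma$ to the right--hand side.
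\end{proof}

We also need the following form of the Sard--Smale theorem (see \cite{Sm} and \cite[Chapter 5]{He}).

\begin{theorem}\label{sard}
Let $P$, $X$, $Y$ be separable Banach spaces and let $\G$ be a $C^1$ map from an open subset of $P\times X$ to $Y$. Assume that at each zero $(h,z)$ of $\G$ the differential $D\G$ is onto and $D_z\G$ is Fredholm of index at most $0$. Then for all $h$ outside a meager set, $D_z\G$ is onto at every zero $(h,z)$.
\end{theorem}

\section{Variational setting and first properties}\label{setting}

We assume that $f\in C^1([0,\infty))$ and that, for some $0<\sigma<\min\{1,p-1\}$ and all $t,t'\ge0$,
\begin{itemize}
\item[$(f_0)$] $\inf_{t>0}f(t)/t>0$;
\item[$(f_1)$] $|f'(t)-pt^{p-1}|\le C(1+t)^{p-1-\sigma}$;
\item[$(f_2)$] $|f'(t)-f'(t')|\le C|t-t'|^\sigma(1+t+t')^{p-1-\sigma}$.
\end{itemize}
Examples are $(1+t)^p$ and $t+t^p$. A positive constant factor in $f$ can be absorbed in $\lambda$.

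If $\tau=\lambda^{1/(p-1)}$ and $v=\tau u$, problem \eqref{P} becomes
\begin{equation}\label{Pt}
-\Delta v=g_\tau(v),\quad v>0\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega,
\end{equation}
where $g_\tau(t)=\tau^pf(t/\tau)$. We set $g_0(t)=t^p$, $G_\tau(t)=\int_0^tg_\tau$ and $\dot g_\tau=\partial_\tau g_\tau$. By $(f_1)$,
\begin{equation}\label{close}
|g_\tau(t)-t^p|\le C\tau^\sigma(\tau+t)^{p-\sigma}.
\end{equation}
The rescaled function $r^mv(x+r\,\cdot)$ solves the equation with $\tau r^m$ in place of $\tau$. For classical solutions the stress tensor
\[
T(\tau,v)=\nabla v\otimes\nabla v-\big(\tfrac12|\nabla v|^2-G_\tau(v)\big)I
\]
is divergence free.

From now on $\Omega=\Omega_h$ with $h\in\D$, the outer normal is $\nu$, and solutions are extended by zero outside $\Omega$. In this section all constants are uniform for $h$ in compact subsets of $\D$.

\begin{lemma}\label{global}
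Every classical solution of \eqref{Pt} satisfies $\tau\le C$ and
\[
\int_\Omega\big(|\nabla v|^2+v^{p+1}\big)+\int_{\partial\Omega}|\nabla v|^2\le C\tau^{p+1}.
\]
\end{lemma}

\begin{proof}
The bound on $\tau$ follows from $(f_0)$ by testing with the first eigenfunction. The Pohozaev identity reads
\[
\frac12\int_{\partial\Omega}x\cdot\nu\,|\nabla v|^2+\int_\Omega\Big(\frac{N-2}2\,vg_\tau(v)-NG_\tau(v)\Big)=0 .
\]
Here $x\cdot\nu\ge c>0$. By \eqref{range} and \eqref{close}, the second integrand is at least $cv^{p+1}-C\tau^{p+1}$. Finally, $\int|\nabla v|^2=\int vg_\tau(v)$.
\end{proof}

Define
\begin{gather*}
e(x,r)=r^{-2\kappa}\int_{B_r(x)}\big(|\nabla v|^2+v^{p+1}\big),\qquad H(x,r)=r^{-2\kappa-1}\int_{\partial B_r(x)}v^2,\\
E(x,r)=r^{-2\kappa}\int_{B_r(x)}\big(\tfrac12|\nabla v|^2-G_\tau(v)\big)+\frac m2H(x,r).
\end{gather*}
These quantities are invariant under rescaling. By the trace and H\"older inequalities,
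\begin{equation}\label{trace}
E\le C\big(e+e^{2/(p+1)}\big).
\end{equation}

\begin{lemma}\label{mono}
There exist positive constants $\alpha$, $r_0$, $\eps_0$, $C_0$, $C$ such that, setting $\tilde E=E+C_0r^\alpha$, every classical solution of \eqref{Pt} satisfies the following for $x\in\overline\Omega$ and $0<r\le r_0$:
\begin{itemize}
\item[$(i)$] $e(x,r)\le C$;
\item[$(ii)$] $\displaystyle\partial_r\tilde E(x,r)\ge r^{-2\kappa}\int_{\partial B_r(x)}\Big(\partial_rv+\frac mr v\Big)^2$;
\item[$(iii)$] $e(x,r/2)\le C\tilde E(x,r)$;
\item[$(iv)$] if $z\in\R^N$ and $e(z,2r)<\eps_0$, then $v\le(4/r)^m$ in $B_{r/2}(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha=\min\{m\sigma,1\}$. By \eqref{close}, replacing $vg_\tau(v)$ or $(p+1)G_\tau(v)$ with $v^{p+1}$ in $r^{-2\kappa}\int_{B_r}$ produces an error $O(r^\alpha(1+e))$. We use the Pohozaev identity in $\Omega\cap B_r(x)$ and
\begin{equation}\label{test}
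\int_{B_r}|\nabla v|^2=\int_{B_r}vg_\tau(v)+\int_{\partial B_r}v\,\partial_rv .
\end{equation}
They give
\begin{multline*}
r^{2\kappa+1}\partial_rE=r\int_{\partial B_r}\Big(\partial_rv+\frac mrv\Big)^2+m\int_{B_r}\big(vg_\tau(v)-(p+1)G_\tau(v)\big)\\
+\frac12\int_{\partial\Omega\cap B_r}(y-x)\cdot\nu\,|\nabla v|^2 .
\end{multline*}
For $x\in\overline\Omega$ and $y\in\partial\Omega$ we have $(y-x)\cdot\nu(y)\ge-C|y-x|^2$. By Lemma \ref{global} the last term is at least $-Cr^2$. Thus
\begin{equation}\label{Eprime}
\partial_rE\ge r^{-2\kappa}\int_{\partial B_r}\Big(\partial_rv+\frac mrv\Big)^2-Cr^{\alpha-1}(1+e).
\end{equation}
Moreover, \eqref{test} yields
\[
(1+2m)E=r^{-2\kappa}\int_{B_r}\Big(\frac{|\nabla v|^2}2+\frac{v^{p+1}}{p+1}\Big)+\frac m2\,\partial_r(rH)+O\big(r^\alpha(1+e)\big).
\]
We integrate this identity over $(0,r)$ and use $H\ge0$. For small $r$ we get
\begin{equation}\label{eE}
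e(x,r/2)\le\frac Cr\int_0^r\big(E(x,t)+Ct^\alpha\big)\,dt .
\end{equation}

Let $K=\sup_{r\le r_0}e(x,r)$, which is finite. By \eqref{trace}, \eqref{Eprime} and Lemma \ref{global}, we have $E(x,t)\le C(r_0)+Cr_0^\alpha K$ for $t\le2r_0$. Then \eqref{eE} gives $K\le C(r_0)+Cr_0^\alpha K$, which proves $(i)$ if $r_0$ is small. Now $(ii)$ follows from \eqref{Eprime}, and $(iii)$ from $(ii)$ and \eqref{eE}, if $C_0$ is large.

In the situation of $(iv)$, by \eqref{trace}, $(ii)$ and $(iii)$, the quantity $e(y,t)$ is as small as we wish for all $y\in\Omega\cap B_r(z)$ and $t\le r/2$, provided $\eps_0$ and $r_0$ are small. Assume that $v\not\equiv0$ in $B_r(z)$. Let $y$ maximize $(r-|y-z|)^mv(y)$ in $B_r(z)$, and put $t=v(y)^{-1/m}$. If $2t<r-|y-z|$, then $v\le2^mv(y)$ in $B_t(y)$. Interior and boundary gradient estimates for the rescaled function then give $e(y,t)\ge c>0$, a contradiction. So the maximum is at most $2^m$, and $(iv)$ follows.
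\end{proof}

For a function $w$, let $S(w)$ be the closed set of points near which $w$ is not essentially bounded.

\begin{lemma}\label{compact}
Let $v_n$ be classical solutions of \eqref{Pt} in $\Omega_{h_n}$, where $h_n\to h$ in $\D$. Let $x_n\in\overline\Omega_{h_n}$, and let either $r_n=1$ or $r_n\to0$. Then a subsequence of $w_n=r_n^mv_n(x_n+r_n\,\cdot)$ converges strongly in $(H^1\cap L^{p+1})_{\rm loc}(\R^N)$ to a function $w$. Moreover, $S(w)$ has one--dimensional Hausdorff measure zero, and the $w_n$ are locally uniformly bounded outside $S(w)$.
\end{lemma}

\begin{proof}
By Lemma \ref{mono}$(i)$ we may assume that $w_n\rightharpoonup w$ and that $(|\nabla w_n|^2+w_n^{p+1})dx$ converges to a measure $\mathfrak m$ with $\mathfrak m(B_r(x))\le Cr^{2\kappa}$ for small $r$. Let $\Sigma$ be the closed set of points $x$ such that $\mathfrak m(\overline B_r(x))\ge\eps_0r^{2\kappa}$ for all $r\le r_0$. It has locally finite $\mathcal H^{2\kappa}$ measure, so $\mathcal H^1(\Sigma)=0$. Outside $\Sigma$ the $w_n$ are locally bounded by Lemma \ref{mono}$(iv)$, so they converge strongly there by elliptic estimates.

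Let $x\in\Sigma$ and let $r$ be small. The distances from $x$ to the points of $\Sigma$ form a closed null set. Hence there is $\chi\in C_c^\infty(B_{2r}(x))$ with $0\le\chi\le1$, $\chi=1$ on $\overline B_r(x)$, $|\nabla\chi|\le C/r$ and $\supp\nabla\chi\cap\Sigma=\emptyset$. Let $x_n'\to x$ be points of the rescaled domains. We test $\dv T=0$ with $\chi(y)(y-x_n')$, and the equation with $\chi w_n$. As in the last two proofs, the bulk terms control $\int\chi(|\nabla w_n|^2+w_n^{p+1})$, and the boundary term costs at most $Cr^2$. The terms containing $\nabla\chi$ pass to the limit. Thus
\[
\eps_0r^{2\kappa}\le\mathfrak m(\overline B_r(x))\le C\int_{B_{2r}(x)}\big(|\nabla w|^2+w^{p+1}+r^{-2}w^2\big)+Cr^2 .
\]
Since $r^{-2}w^2\le\delta r^{2\kappa-N}+C_\delta w^{p+1}$ for every $\delta>0$, we conclude that
\[
\liminf_{r\to0}\,r^{-2\kappa}\int_{B_{r}(x)}\big(|\nabla w|^2+w^{p+1}\big)>0\qquad\text{for all }x\in\Sigma .
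\]
Such points belong to $S(w)$, because the bound $w\le C$ near $x$ would give $\int_{B_r}|\nabla w|^2\le Cr^{N-2}$. So $\Sigma=S(w)$. The points where a locally integrable function has positive upper $2\kappa$--density form an $\mathcal H^{2\kappa}$--null set. Hence $\mathcal H^{2\kappa}(\Sigma)=0$ and $\mathfrak m(\Sigma)=0$, which gives strong convergence.
\end{proof}

Let $\K$ be the closure, in $\D\times[0,\infty)\times(H^1\cap L^{p+1})(\R^N)$, of the set of triples $(h,\tau,v)$ such that $v$ is a classical solution of \eqref{Pt} in $\Omega_h$. We call \emph{blow--up} a limit $w$ as in Lemma \ref{compact} with $r_n\to0$.

\begin{remark}\label{diag}
Lemma \ref{mono}, with $(ii)$ in integrated form, passes to the elements of $\K$. It also passes to blow--ups, with $\tau=0$, $C_0=0$ and $r_0=\infty$. By a diagonal argument, Lemma \ref{compact} applies to sequences in $\K$ and to rescalings of a blow--up, and the limits of such rescalings are blow--ups.

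Consider a blow--up $w$ for which the rescaled domains exhaust $\R^N$, and assume that $E(0,r)$ is a positive constant. By Lemma \ref{mono}$(ii)$, $w$ is homogeneous of degree $-m$. Then $S(w)$ is a cone of zero length, so $S(w)\subset\{0\}$. Hence $w=U_\infty$ by Theorem \ref{known}$(i)$. We denote by $\Theta>0$ the constant value of $E(0,r)$ for $U_\infty$.
\end{remark}

\begin{definition}\label{sing}
Let $\tau>0$. A \emph{singular solution} of \eqref{Pt} is a function $v$ which solves \eqref{Pt} classically outside a nonempty finite set $S=\{y_1,\dots,y_n\}\subset\Omega$ and satisfies, for each $j$,
\[
\lim_{x\to y_j}|x-y_j|^mv(x)=\Lambda,\qquad \F_j(\tau,v):=\int T(\tau,v)\nabla\chi_j=0 .
\]
Here the $\chi_j\in C_c^\infty(\Omega)$ have disjoint supports and $\chi_j=1$ near $y_j$. The \emph{force} $\F_j\in\R^N$ does not depend on $\chi_j$, since $\dv T=0$ outside $S$.
\end{definition}

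\begin{proposition}\label{points}
If $(h,\tau,v)\in\K$ and $v$ is unbounded, then $\tau>0$ and $v$ is a singular solution. Moreover, $\tilde E(y,r)\to\Theta$ as $r\to0$ for each $y\in S(v)$.
\end{proposition}

\begin{proof}
Lemma \ref{global} gives $\tau>0$. Let $y\in S(v)$ and let $w$ be a limit of $r^mv(y+r\,\cdot)$ along a sequence $r\to0$. By Lemma \ref{mono}, $w\ne0$ and $\tilde E(y,r)$ has a positive limit.

Suppose that $y\in\partial\Omega$. Then $w$ solves $-\Delta w=w^p$ in a half--space with zero boundary values, outside $S(w)$. It is a limit of rescaled classical solutions $w_n$. By Lemma \ref{global}, the integral of $|\nabla w_n|^2$ over the rescaled boundary is at most $Cr_n^{1-2\kappa}$, which tends to zero. Outside $S(w)$ the convergence is in $C^1$ up to the boundary. So the normal derivative of $w$ vanishes there, which contradicts Hopf's lemma.

Hence $y\in\Omega$, and $w=U_\infty$ by Remark \ref{diag}. The convergence is uniform on the unit sphere and holds along the whole family $r\to0$. So $y$ is isolated in $S(v)$ and $|x-y|^mv\to\Lambda$. The compact set $S(v)$ is therefore finite. The forces vanish for classical solutions, and they pass to the limit.
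\end{proof}

\begin{proposition}\label{neck}
Let $(h_n,\tau_n,v_n)\to(h,\tau,v)$ in $\K$, with $S(v)=\{y\}$. If $v_n$ is bounded, let $y_n$ be a maximum point of $v_n$ and $\eps_n=v_n(y_n)^{-1/m}$. Otherwise let $y_n\in S(v_n)$ and $\eps_n=0$. Then $y_n\to y$, $\eps_n\to0$, and:
\begin{itemize}
\item[$(i)$] along the indices with $\eps_n>0$, we have $\eps_n^mv_n(y_n+\eps_n\,\cdot)\to U$ in $C^1_{\rm loc}(\R^N)$;
\item[$(ii)$] for every $\delta>0$ there exist $R$, $r>0$ such that, for large $n$,
\[
\big|\,|x-y_n|^mv_n(x)-\Lambda\big|\le\delta\qquad\text{if }R\eps_n<|x-y_n|\le r .
\]
\end{itemize}
\end{proposition}

\begin{proof}
The first claim holds because the $v_n$ are uniformly bounded away from $y$, while $v$ is unbounded.

In $(i)$, a subsequence converges to a positive entire solution $W\le W(0)=1$ of $-\Delta W=W^p$. For $W$, the function $E(0,R)$ is nondecreasing, bounded and positive. By Remark \ref{diag}, $R^mW(R\,\cdot)\to U_\infty$ and $E(0,R)\to\Theta$ as $R\to\infty$. In particular $W=O(|x|^{-m})$, and $W=U$ by Theorem \ref{known}.

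To prove $(ii)$, it suffices to show that $r_n^mv_n(y_n+r_n\,\cdot)\to U_\infty$ uniformly on the unit sphere whenever $r_n\to0$ and $\eps_n/r_n\to0$. Let $\tilde E_n$ refer to $v_n$. For fixed small $r$, $\tilde E_n(y_n,r)$ converges to $\tilde E(y,r)$, which is close to $\Theta$. For fixed large $R$, $\tilde E_n(y_n,R\eps_n)$ converges to a value close to $\Theta$; if $\eps_n=0$ we use $\tilde E_n(y_n,0^+)=\Theta$ instead. By monotonicity, $\tilde E_n(y_n,tr_n)\to\Theta$ for every $t>0$. So Remark \ref{diag} applies.
\end{proof}

\section{Nondegenerate singular solutions}\label{nondeg}

Let $v$ be a singular solution with singular set $S=\{y_1,\dots,y_n\}$, and let $\rho=\dist(\cdot,S)$. We will use two consequences of $(f_1)$ and $(f_2)$. If $\tau,\tau'$ lie in a compact subset of $(0,\infty)$ and $0\le t,t'\le C\rho^{-m}$, then
\begin{gather}
|\dot g_\tau(t)|\le C\rho^{-m-2+m\sigma},\label{gdot}\\
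\rho^2|g'_{\tau'}(t')-g'_\tau(t)|+\rho^{m+2}|\dot g_{\tau'}(t')-\dot g_\tau(t)|\le C\big(|\tau'-\tau|+\rho^m|t'-t|\big)^\sigma.\label{holder}
\end{gather}

\begin{lemma}\label{rate}
There is $\delta_0>0$ such that $v-\sum_j\chi_jU_\infty(\cdot-y_j)\in X_{\kappa+\delta_0}$ and $\rho^2g'_\tau(v)-\beta=O(\rho^{\delta_0})$.
\end{lemma}

\begin{proof}
The difference $w$ is $O(\rho^{-m})$, so it belongs to $X_\gamma$ for $\gamma<\kappa$ by local elliptic estimates. Near $y_j$, write $v^p-U_\infty(\cdot-y_j)^p=Vw$, so that $\rho^2V\to\beta$. By \eqref{close}, $-\Delta w-Vw=O(\rho^{-m-2+m\sigma})$. Since $\kappa<1-\kappa$, Lemma \ref{linear}$(ii)$ gives the first claim. The second follows from \eqref{embed} and $(f_1)$.
\end{proof}

Put $L=-\Delta-g'_\tau(v)$ and $\partial_cv=c\cdot\nabla v$. For $b=(b_1,\dots,b_n)\in\R^{Nn}$, let
\[
Z_b=\sum_j\chi_j\,\partial_{b_j}v .
\]
Since $L\partial_cv=0$ outside $S$, the function $LZ_b$ is supported in $\bigcup_j\supp\nabla\chi_j$. By Lemma \ref{rate}, $\partial_cv$ has exact order $\rho^{-m-1}$ if $c\ne0$. Hence
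\begin{equation}\label{Zb}
Z_b\notin X_{-\gamma}\qquad\text{if }b\ne0\text{ and }\gamma<1-\kappa .
\end{equation}

Let $\ell(\phi,t)\in\R^{Nn}$ be the derivative of $\F=(\F_1,\dots,\F_n)$ at $(\tau,v)$, where $t$ is the variation of $\tau$ and $\phi$ that of $v$. Integration by parts gives
\begin{equation}\label{ell}
b\cdot\ell(\phi,0)=\int\phi\,LZ_b=\sum_j\int\nabla\chi_j\cdot\big(\partial_{b_j}v\,\nabla\phi-\phi\,\nabla\partial_{b_j}v\big).
\end{equation}
If $L\phi=t\dot g_\tau(v)$ outside $S$, the linearized stress tensor is divergence free, so $\ell(\phi,t)$ does not depend on the cutoffs. Small translations of $v$ have zero force. Therefore, for every choice of cutoffs,
\begin{equation}\label{transl}
\ell(\partial_cv,0)=0\qquad\text{for all }c\in\R^N .
\end{equation}

For $0<\gamma\le\kappa$, let $\hat X_\gamma=X_\gamma\oplus\{Z_b:b\in\R^{Nn}\}$ and define
\[
\LL:\hat X_\gamma\times\R\to Y_\gamma\times\R^{Nn},\qquad \LL(\phi,t)=\big(L\phi-t\dot g_\tau(v),\ \ell(\phi,t)\big).
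\]
By Lemma \ref{linear} and \eqref{gdot}, $\LL$ is a Fredholm operator of index $1-n$. Its kernel depends neither on $\gamma$ nor on the cutoffs.

\begin{definition}
A singular solution is \emph{nondegenerate} if $n=1$ and $\LL$ is an isomorphism. We denote by $\D_*$ the set of $h\in\D$ such that $v$ is nondegenerate whenever $(h,\tau,v)\in\K$ and $v$ is unbounded.
\end{definition}

\begin{lemma}\label{dual}
Let $(\psi,c)\in Y_\gamma'\times\R^{Nn}$ be nonzero and annihilate $\LL(\hat X_\gamma\times\{0\})$. Then $\psi\in X_{-\gamma}$, and $\Psi=\psi+Z_c$ satisfies
\[
\Psi\not\equiv0,\qquad L\Psi=0\ \text{ in }\Omega\setminus S,\qquad\Psi=0\ \text{ on }\partial\Omega,\qquad\ell(\Psi,0)=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{ell}, the assumption reads
\begin{equation}\label{ann}
\int\psi\,L\phi+\int\phi\,LZ_c=0\qquad\text{for all }\phi\in\hat X_\gamma .
\end{equation}
Taking $\phi\in X_\gamma$ gives the equation and the boundary condition. Elliptic estimates on dyadic annuli then give $\psi\in X_{-\gamma}$, and $\Psi\not\equiv0$ by \eqref{Zb}. Taking $\phi=Z_b$ in \eqref{ann}, we get
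\[
b\cdot\ell(\Psi,0)=\int\big(Z_c\,LZ_b-Z_b\,LZ_c\big)=\sum_j\int\nabla(\chi_j^2)\cdot\big(\partial_{b_j}v\,\nabla\partial_{c_j}v-\partial_{c_j}v\,\nabla\partial_{b_j}v\big).
\]
This vanishes by \eqref{ell} and \eqref{transl}, applied with the cutoffs $\chi_j^2$.
\end{proof}

\begin{proposition}\label{generic}
The set $\D_*$ is open in $\D$. For every integer $k\ge3$, the set $\D_*\cap C^k$ is dense in $\D\cap C^k$ for the $C^k$ topology.
\end{proposition}

\begin{proof}
{\sl Step 1: local charts.} Fix $h^0\in\D\cap C^k$ and distinct points $y_1^0,\dots,y_n^0$ of $\Omega^0=\Omega_{h^0}$, with cutoffs $\chi_j$. Choose $\eta_j\in C_c^\infty(\Omega^0)$ with disjoint supports and $\eta_j=1$ near $\supp\chi_j$. Choose a smooth $\eta_0$ which equals $1$ near $\partial\Omega^0$ and vanishes near the origin and near the supports of $\eta_1,\dots,\eta_n$. For $(h,b)$ close to $(h^0,0)$, the map
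\[
\Phi(x)=x+\eta_0(x)\Big(\frac{h}{h^0}\Big(\frac x{|x|}\Big)-1\Big)x+\sum_{j=1}^n\eta_j(x)\,b_j
\]
is a diffeomorphism of $\overline{\Omega^0}$ onto $\overline\Omega_h$. It is a translation near each $\supp\chi_j$. Let $\Delta_\Phi$ be the pull--back of the Laplacian. For $w\in X_\kappa$, write $\tilde v=\sum_j\chi_jU_\infty(\cdot-y_j^0)+w$ and define
\[
\G(h,\tau,b,w)=\big(-\Delta_\Phi\tilde v-g_\tau(\tilde v),\ \F(\tau,\tilde v)\big)\in Y_\kappa\times\R^{Nn}.
\]
We consider $\G$ on the open set where $\tau>0$ and $\tilde v\ge c\rho^{-m}\dist(\cdot,\partial\Omega^0)$ for some $c>0$. By \eqref{close}, \eqref{gdot}, \eqref{holder} and dominated convergence, $\G$ is well defined and of class $C^1$. By Lemma \ref{rate} and Hopf's lemma, its zeros correspond through $v=\tilde v\circ\Phi^{-1}$ to the singular solutions in $\Omega_h$ with singular points $y_j^0+b_j$.

Consider a zero of $\G$ and a variation $(\dot h,t,\dot b,\dot w)$. Let $\dot\Phi$ be the corresponding variation of $\Phi$, and put
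\[
\xi=\dot\Phi\circ\Phi^{-1},\qquad\phi=\dot w\circ\Phi^{-1}-\xi\cdot\nabla v .
\]
We differentiate the identity $\Delta_\Phi(v\circ\Phi)=(\Delta v)\circ\Phi$ with respect to $\Phi$ and use \eqref{transl}. This shows that the variation of $\G$ is
\begin{equation}\label{DG}
\big((L\phi-t\dot g_\tau(v))\circ\Phi,\ \ell(\phi,t)\big).
\end{equation}
If $\dot h=0$, the map $(\dot b,\dot w)\mapsto\phi$ is an isomorphism onto $\hat X_\kappa$. So, up to isomorphisms, the differential of $\G$ in $z=(\tau,b,w)$ is $\LL$, which has index $1-n\le0$.

{\sl Step 2: $D\G$ is onto at each zero.} Its range is closed. If it is not the whole space, it has a nonzero annihilator $(\psi,c)$. Let $\Psi$ be given by Lemma \ref{dual}. Take the variation $(\dot h,0,0,0)$. Then $\phi=-\xi\cdot\nabla v$ vanishes near the supports of the cutoffs, and Green's formula gives
\[
0=\int_{\Omega_h}\Psi\,L\phi=-\int_{\partial\Omega_h}\frac{\dot h}{h}\,(x\cdot\nu)\,\partial_\nu v\,\partial_\nu\Psi\qquad\text{for all }\dot h .
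\]
Since $x\cdot\nu>0$ and $\partial_\nu v<0$, we get $\partial_\nu\Psi=0$ on $\partial\Omega_h$. By unique continuation $\Psi\equiv0$ in the connected set $\Omega_h\setminus S$, which contradicts Lemma \ref{dual}.

{\sl Step 3: density.} By Theorem \ref{sard}, for all $h$ outside a meager set, $\LL$ is onto at every zero in the chart. Since its index is $1-n$, this forces $n=1$ and nondegeneracy. For each $n$, the configurations $(h,y_1,\dots,y_n)$ form a separable metric space, so countably many charts cover all singular solutions. By Proposition \ref{points} and Baire's theorem, $\D_*\cap C^k$ is dense.

{\sl Step 4: openness.} Let $h_n\to h\in\D_*$, and let $(h_n,\tau_n,v_n)\in\K$ with $v_n$ unbounded. By Lemma \ref{compact}, a subsequence converges to some $(h,\tau,v)\in\K$ with $v$ unbounded. So $v$ is nondegenerate, with one singular point $y$. We apply Proposition \ref{neck} with $\eps_n=0$. For large $n$, $v_n$ has a single singular point, and in the chart centered at $(h,y)$ we have $\rho^m(\tilde v_n-v)\to0$ uniformly. Moreover, $\tilde v_n\to v$ in $W^{2,q}$ away from $y$. By \eqref{gdot} and \eqref{holder}, the operators $D_z\G$ converge in norm. So $v_n$ is nondegenerate for large $n$. This proves that $h$ is an interior point of $\D_*$.
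\end{proof}

The next result is the source of the multiplicity.

\begin{proposition}\label{osc}
Let $(h,\tau,v)\in\K$, with $v$ a nondegenerate singular solution. There is a complex number $a_*\ne0$ with the following property. Let $(h,\tau_n,v_n)\to(h,\tau,v)$ in $\K$.
\begin{itemize}
\item[$(i)$] If the $v_n$ are unbounded functions, then $(\tau_n,v_n)=(\tau,v)$ for large $n$.
\item[$(ii)$] If each $v_n$ is bounded and $\eps_n=\|v_n\|_\infty^{-1/m}$, then
\[
\tau_n-\tau=\eps_n^\kappa\big(\re(a_*\eps_n^{i\omega})+o(1)\big).
\]
\end{itemize}
\end{proposition}

\begin{proof}
After a translation, the singular point is the origin and $\rho=|x|$. Let $y_n$, $\eps_n$ be as in Proposition \ref{neck}. Fix $\gamma\in(0,\kappa)$ so small that
\[
2\gamma\le\delta_0,\qquad\kappa':=(\kappa-\gamma)(1+\sigma)>\kappa .
\]
With $\eta=\eta_1$ as in the previous proof, put
\[
\Phi_n=\mathrm{id}+\eta\,y_n,\qquad w_n=v_n\circ\Phi_n-v,\qquad t_n=\tau_n-\tau .
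\]

{\sl Step 1: the equation for the difference.} We subtract the equations of $v_n\circ\Phi_n$ and $v$, and argue as for \eqref{DG}. Both functions have zero force, so
\[
L(w_n-\eta\,\partial_{y_n}v)-t_n\dot g_\tau(v)=Q_n+Q_n',\qquad\ell(w_n,t_n)=q_n .
\]
Here $Q_n$ is the Taylor remainder of $(\tau,v)\mapsto g_\tau(v)$. By \eqref{holder},
\begin{equation}\label{Q}
|Q_n|\le C\rho^{-m-2}\big(|t_n|+\rho^m|w_n|\big)^{1+\sigma}\quad\text{wherever }\rho^m|w_n|\le1 .
\end{equation}
The term $Q'_n$ is the remainder coming from $\Delta_{\Phi_n}$, and it is supported in $\supp\nabla\eta$. Let $d_n$ be the sum of $|t_n|$, $|y_n|$ and the $W^{2,q}$ norm of $w_n$ outside a small fixed ball around the origin. Then $d_n\to0$ and
\begin{equation}\label{Qp}
\|Q'_n\|_{L^q}+|q_n|\le Cd_n^{1+\sigma}.
\end{equation}

Let $\zeta$ be smooth and radial, with $0\le\zeta\le1$, $\zeta=0$ in $B_1$ and $\zeta=1$ outside $B_2$. For $R\ge1$, put $\zeta_n=\zeta(\cdot/(R\eps_n))$, with $\zeta_n=1$ if $\eps_n=0$. Then $\phi_n=\zeta_nw_n-\eta\,\partial_{y_n}v$ belongs to $\hat X_\gamma$. By \eqref{transl}, for large $n$,
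\begin{equation}\label{key}
\LL(\phi_n,t_n)=\big(K_n+\zeta_nQ_n+Q'_n-(1-\zeta_n)t_n\dot g_\tau(v),\ q_n\big),
\end{equation}
where $K_n=-2\nabla\zeta_n\cdot\nabla w_n-w_n\Delta\zeta_n$. If $\eps_n>0$, Proposition \ref{neck}$(i)$ gives
\begin{equation}\label{inner}
\eps_n^mw_n(\eps_n\,\cdot)\to D:=U-U_\infty\quad\text{in }C^1_{\rm loc}(\R^N\setminus\{0\}).
\end{equation}

{\sl Step 2: a rough estimate.} Let $A_n=\|\zeta_nw_n\|_{X_\gamma}+|y_n|+|t_n|$, so that $d_n\le CA_n$. By Proposition \ref{neck}$(ii)$, given $\delta>0$ we can choose $R$ so that $|t_n|+\rho^m|w_n|\le\delta$ in $\{\rho>R\eps_n\}$ for large $n$. Since $\rho^{-m-2}\in Y_\gamma$, \eqref{Q} gives $\|\zeta_nQ_n\|_{Y_\gamma}\le C\delta^\sigma A_n$. By \eqref{inner}, $\|K_n\|_{Y_\gamma}\le C_R\,\eps_n^{\kappa-\gamma}$. The other terms in \eqref{key} are $o(A_n)$. As $\LL$ is an isomorphism, for a suitable $R=R_0$ and large $n$ we get
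\begin{equation}\label{rough}
A_n\le C\eps_n^{\kappa-\gamma}.
\end{equation}
If $\eps_n=0$, this proves $(i)$. From now on $\eps_n>0$. By \eqref{embed} and \eqref{rough},
\begin{equation}\label{rough2}
|t_n|+\rho^m|w_n|\le C(\eps_n/\rho)^{\kappa-\gamma}\quad\text{if }\rho\ge2R_0\eps_n .
\end{equation}

{\sl Step 3: the dual solution.} Since $\LL$ is an isomorphism, there is a nonzero $(\psi,c)\in Y'_\gamma\times\R^N$ such that
\[
\big\langle(\psi,c),\LL(\phi,t)\big\rangle=t\qquad\text{for all }(\phi,t)\in\hat X_\gamma\times\R .
\]
By Lemmas \ref{dual}, \ref{rate} and \ref{linear}$(iii)$, near the origin
\begin{equation}\label{psi}
\psi=\rho^{-\frac{N-2}2}\big(\re(a\rho^{i\omega})+O(\rho^\gamma)\big)
\end{equation}
for some complex $a$. If $a=0$, then $\Psi=\psi+Z_c$ belongs to $\hat X_\gamma$. By Lemma \ref{dual}, $(\Psi,0)$ would be a nonzero element of the kernel of $\LL$. Hence $a\ne0$.

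{\sl Step 4: the expansion.} Let $R\ge2R_0$ and pair \eqref{key} with $(\psi,c)$. The left--hand side gives $t_n$. By \eqref{Qp} and \eqref{rough}, the terms $Q'_n$ and $q_n$ contribute $O(\eps_n^{\kappa'})$. The term with $1-\zeta_n$ contributes $O(|t_n|(R\eps_n)^\kappa)$. Both are $o(\eps_n^\kappa)$. By \eqref{Q}, \eqref{rough2} and \eqref{psi},
\[
\int|\psi\,\zeta_nQ_n|\le C\int_{R\eps_n}^\infty r^{\kappa-1}\Big(\frac{\eps_n}r\Big)^{\kappa'}dr\le C\eps_n^\kappa R^{\kappa-\kappa'},
\]
with $C$ independent of $R$. Finally, put $\Xi(x)=|x|^{-\frac{N-2}2+i\omega}$ and $\zeta^R=\zeta(\cdot/R)$. By \eqref{inner}, \eqref{psi} and an integration by parts,
\[
\int\psi K_n=\eps_n^\kappa\big(\re(aI_R\,\eps_n^{i\omega})+o(1)\big),\qquad I_R=\int\nabla\zeta^R\cdot\big(D\nabla\Xi-\Xi\nabla D\big).
\]
By Theorem \ref{known}$(iii)$, $r^{N-1}(D\,\partial_r\Xi-\Xi\,\partial_rD)\to i\omega\overline{b_0}$ as $r\to\infty$. So $I_R\to I_\infty:=i\omega\overline{b_0}\,|S^{N-1}|\ne0$. With $a_*=aI_\infty$ we obtain
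\[
\limsup_{n\to\infty}\big|\eps_n^{-\kappa}t_n-\re(a_*\eps_n^{i\omega})\big|\le CR^{\kappa-\kappa'}+|a|\,|I_R-I_\infty| .
\]
Letting $R\to\infty$ proves $(ii)$.
\end{proof}

\section{Existence and multiplicity results}\label{results}

We return to problem \eqref{P}. We call $u$ a singular solution of \eqref{P} if $\lambda^{1/(p-1)}u$ is a singular solution of \eqref{Pt}. The first theorem holds in every strictly star--shaped domain.

\begin{theorem}\label{all}
Assume \eqref{range} and $(f_0)$--$(f_2)$, and let $\Omega=\Omega_h$ with $h\in\D$. Then \eqref{P} has classical solutions $(\lambda_n,u_n)$ with $\|u_n\|_\infty\to\infty$. Every such sequence has a subsequence converging in $\R\times H^1_0(\Omega)$ to a pair $(\lambda,u)$, where $\lambda>0$ and $u$ is a singular solution. In particular, $u$ has finitely many singular points $y$, all in $\Omega$, and
\[
\lim_{x\to y}|x-y|^{\frac2{p-1}}u(x)=\Lambda\,\lambda^{-\frac1{p-1}} .
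\]
\end{theorem}

\begin{theorem}\label{main}
Assume \eqref{range} and $(f_0)$--$(f_2)$, and let $\Omega=\Omega_h$ with $h$ in the open and dense set $\D_*$. Then there are finitely many singular solutions $(\lambda_1^*,u_1^*),\dots,(\lambda_J^*,u_J^*)$ of \eqref{P}, $J\ge1$, each with exactly one singular point, and constants $a_j>0$, $\vartheta_j\in\R$, with the following properties.
\begin{itemize}
\item[$(i)$] Let $(\lambda_n,u_n)$ be classical solutions with $M_n=\|u_n\|_\infty\to\infty$. Then a subsequence converges in $\R\times H^1_0(\Omega)$ to some $(\lambda_j^*,u_j^*)$, and along it
\begin{equation}\label{law}
\lambda_n-\lambda_j^*=M_n^{-\kappa/m}\Big(a_j\cos\Big(\frac\omega m\log M_n+\vartheta_j\Big)+o(1)\Big).
\end{equation}
In particular, if $\lambda\notin\{\lambda_1^*,\dots,\lambda_J^*\}$, the classical solutions of \eqref{P} are uniformly bounded.
\item[$(ii)$] For at least one $j$, problem \eqref{P} with $\lambda=\lambda_j^*$ has a sequence of classical solutions $u_n$ with $\|u_n\|_\infty\to\infty$ and $u_n\to u_j^*$ in $H^1_0(\Omega)$. Moreover, the number of classical solutions of \eqref{P} tends to infinity as $\lambda\to\lambda_j^*$.
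\end{itemize}
\end{theorem}

\begin{remark}
Since $\D_*$ is open, Proposition \ref{generic} shows that it also contains a $C^\infty$--dense set of smooth domains. In particular, Theorem \ref{main} holds in generic smooth convex domains of positive curvature. We do not know whether $(ii)$ holds for every $h\in\D$, or for $p\ge\frac{N+1}{N-3}$. The upper bound on $p$ is used in Theorem \ref{known}, and to ensure that singular sets have zero length and stay away from the boundary.
\end{remark}

\begin{proof}[Proof of Theorem \ref{all}]
By $(f_0)$, either $f(0)>0$, or $f(0)=0<f'(0)$. By Rabinowitz's global theorems \cite{Ra}, the closure of the set of classical solutions contains an unbounded closed connected set $\mathcal C\subset[0,\infty)\times C(\overline\Omega)$. It emanates from $(0,0)$ in the first case, and from the first bifurcation point in the second. By Lemma \ref{global}, $\lambda$ is bounded on $\mathcal C$. So $\|u\|_\infty$ is unbounded on $\mathcal C$.

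Now let $\|u_n\|_\infty\to\infty$, and put $\tau_n=\lambda_n^{1/(p-1)}$ and $v_n=\tau_nu_n$. By Lemma \ref{compact}, a subsequence of $(\tau_n,v_n)$ converges to some $(\tau,v)$ with $(h,\tau,v)\in\K$.

Suppose that $\tau=0$. Then $v=0$ by Lemma \ref{global}, and $v_n\to0$ uniformly by Lemma \ref{compact} and elliptic estimates. Since
\[
-\Delta u_n\le C\lambda_n+Cv_n^{p-1}u_n ,
\]
the maximum principle gives $\|u_n\|_\infty\le C+o(1)\|u_n\|_\infty$, a contradiction. So $\tau>0$ and $\|v_n\|_\infty\to\infty$. By Lemma \ref{compact}, $v$ is unbounded, and Proposition \ref{points} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the pairs $(\tau,v)$ such that $(h,\tau,v)\in\K$ and $v$ is unbounded. They form a compact set by Lemma \ref{compact}, which is nonempty by Theorem \ref{all}. They are nondegenerate because $h\in\D_*$, and hence isolated by Proposition \ref{osc}$(i)$. So there are finitely many of them, and they define the pairs $(\lambda_j^*,u_j^*)$. Part $(i)$ follows from Theorem \ref{all} and Proposition \ref{osc}$(ii)$, because $\lambda_n=\tau_n^{p-1}$ and $\eps_n=(\tau_nM_n)^{-1/m}$.

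To prove $(ii)$, let $K=e^{2\pi m/\omega}$ and let $M$ be large. The set
\[
\mathcal C\cap\{M\le\|u\|_\infty\le KM\}
\]
is compact. It contains a connected set $\mathcal C_M$ which meets both levels $\|u\|_\infty=M$ and $\|u\|_\infty=KM$. Otherwise, by Whyburn's lemma \cite{Wh}, it would split into two disjoint compact sets, each missing one of the two levels, and $\mathcal C$ would be disconnected. By elliptic estimates, $\mathcal C_M$ is also connected in $\R\times H^1_0(\Omega)$.

Choose pairwise disjoint open neighborhoods of the $(\lambda_j^*,u_j^*)$ in $\R\times H_0^1(\Omega)$. By $(i)$, for large $M$ the set $\mathcal C_M$ is contained in their union. Hence it lies in one of them, say the one with index $j(M)$. The expansion \eqref{law} holds along every sequence, so it holds uniformly on $\mathcal C_M$ as $M\to\infty$. On $\mathcal C_M$ the function $\frac\omega m\log\|u\|_\infty$ covers an interval of length $2\pi$. Therefore $\lambda-\lambda^*_{j(M)}$ takes both signs on $\mathcal C_M$. By connectedness, the values of $\lambda$ on $\mathcal C_M$ cover a neighborhood of $\lambda^*_{j(M)}$.

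Finally, choose a sequence $M\to\infty$ along which $j(M)$ is a constant $j$ and the intervals $[M,KM]$ are pairwise disjoint. Each of the disjoint sets $\mathcal C_M$ contains a solution for $\lambda=\lambda_j^*$, and one for every $\lambda$ close enough to $\lambda_j^*$. This proves $(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mod0}]
Let $a(u)=1+u^{2s}$ and $z=\int_0^u\sqrt{a(t)}\,dt$. Then $u$ solves \eqref{model} if and only if $z$ solves \eqref{P} with
\[
f(z)=\frac{u+u^{\mu-1}}{\sqrt{a(u)}},\qquad
f'(z)=\frac{1+(\mu-1)u^{\mu-2}}{a(u)}-\frac{s\,u^{2s}(1+u^{\mu-2})}{a(u)^2}.
\]
Put $p=\frac\mu{s+1}-1$, which satisfies \eqref{range}. The function $f'$ is locally H\"older continuous on $[0,\infty)$, and $f'(0)>0$. As $z\to\infty$, we have $f'(z)=c\,pz^{p-1}(1+O(z^{-\sigma}))$ for some $c,\sigma>0$, and $f''(z)=O(z^{p-2})$. So $f/c$ satisfies $(f_0)$--$(f_2)$, after decreasing $\sigma$ if necessary. The conclusion follows from Theorem \ref{main}$(ii)$.
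\end{proof}

\end{document}
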